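# The generalised Baker–Schmidt problem for dual approximation on real and p-adic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the convergence case of the Jarník-type theorem for dual approximation on every nondegenerate submanifold of $\mathbb R^n$ and every nondegenerate analytic submanifold of $\mathbb Q_p^n$. With the known divergence case, this gives a zero–infinity law for Hausdorff measures. In particular, on such a manifold of dimension $d$, the points of Diophantine exponent at least $v\ge n$ form a set of dimension $d-1+(n+1)/(v+1)$. The same formula holds on a connected real analytic manifold if and only if its affine span contains a point that is not very well approximable.

## 1. Introduction

Let $k$ be $\mathbb R$ or $\mathbb Q_p$. We write $|\cdot|$ for the absolute value of $k$ and the sup norm on $k^d$, and $\|a\|$ for the archimedean sup norm of an integer vector. Fix an integer $l\ge2$. *Smooth* means $C^l$ if $k=\mathbb R$ and analytic if $k=\mathbb Q_p$.

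Let $U\subset k^d$ be nonempty and open. A smooth map $f:U\to k^n$ is *nondegenerate in an affine subspace* $\mathcal L$ if $f(U)\subset\mathcal L$ and, at every point, its partial derivatives of orders $1,\dots,l$ span the linear part of $\mathcal L$. It is *nondegenerate* if this holds with $\mathcal L=k^n$. Our results are local, so one may also allow a set of degenerate points that is null for the measure in question.

For $y\in k^n$ put $\tilde y=(1,y)$. Let $w(y)$ be the supremum of those $v$ for which
$$|a\cdot\tilde y|<\|a\|^{-v}\quad(k=\mathbb R),\qquad |a\cdot\tilde y|<\|a\|^{-v-1}\quad(k=\mathbb Q_p)$$
has infinitely many solutions $a\in\mathbb Z^{n+1}$. The $p$-adic normalisation is that of the $\mathbb Z[1/p]$-exponent of Datta and Ghosh [DG1]. Always $w(y)\ge n$, with equality almost everywhere.

A manifold is *extremal* if $w=n$ at almost all of its points. Nondegenerate manifolds are extremal [KM, KT]. The *generalised Baker–Schmidt problem* asks for the Hausdorff dimension and measure of the exceptional sets. The expected dimension is
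$$\dim\{x\in U: w(f(x))\ge v\}=d-1+\frac{n+1}{v+1}\qquad(v\ge n).\tag{1}$$

### Previous results

The lower bounds are known. Baker and Schmidt [BS] proved the lower bound in (1) for the Veronese curve $(x,\dots,x^n)$. Dickinson and Dodson [DD] proved it for all real extremal manifolds. The divergence theorem for Hausdorff measures is due to Beresnevich, Dickinson and Velani [BDV]. Its inhomogeneous version is due to Badziahin, Beresnevich and Velani [BBV], and its $p$-adic version to Datta and Ghosh [DG2].

The matching upper bound is called "a key open problem" in [BBV]; see also [HSS1, HS, HSW]. To my knowledge, the best results are the following.

* **Dimension over $\mathbb R$.** Formula (1) holds for planar curves (R. C. Baker [Ba]) and Veronese curves (Bernik [Be]). For general nondegenerate curves it is known for $v$ up to $n+1/(4n)$ (Beresnevich, Bernik and Dodson [BBD]).
* **Hausdorff measure on real curves.** The convergence theorem holds for the parabola [Hus] and for planar curves [Hua, BHH]. It holds for the cubic Veronese curve under conditions on the approximating function [P, HSS2].
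* **Higher dimensions.** The convergence theorem holds for hypersurfaces with nonsingular Hessian [HSS1], and for some manifolds of higher codimension under a strong Hessian condition [HS].
* **Over $\mathbb Q_p$.** There are results for Veronese curves (Bernik and Morotskaya; see [HSW]) and for $d\ge2$ under Hessian conditions [HSW].

For Lebesgue measure, the convergence theorem is known on all real nondegenerate manifolds [Ber, BKM, BBV].

### New results

Call a dimension function $h(r)=r^{d-1}g(r)$ *admissible* if $g$ is continuous and nondecreasing, $g(r)/r$ is nonincreasing, and
$$\lim_{r\to0}\frac{\log g(r)}{\log r}=\sigma\in(0,1].$$
This includes $h(r)=r^s$ for all $d-1<s\le d$.

**Theorem 1.** *Let $f:U\to k^n$ be nondegenerate and let $h$ be admissible.*

*(a) Let $k=\mathbb R$ and let $\theta:U\to\mathbb R$ be smooth. Let $\Psi:\mathbb Z^n\setminus\{0\}\to(0,\infty)$ satisfy $\Psi(\mathbf q)\ge\Psi(\mathbf q')$ whenever $|q_i|\le|q_i'|$ for all $i$. Let $\mathcal W$ be the set of $x\in U$ such that*
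$$\operatorname{dist}(\mathbf q\cdot f(x)+\theta(x),\mathbb Z)<\Psi(\mathbf q)$$
*for infinitely many $\mathbf q$. Then*
$$\sum_{\mathbf q\ne0}\|\mathbf q\|\,g\!\left(\frac{\Psi(\mathbf q)}{\|\mathbf q\|}\right)<\infty\quad\Longrightarrow\quad\mathcal H^h(\mathcal W)=0.$$

*(b) Let $k=\mathbb Q_p$ and let $\psi:\mathbb N\to(0,\infty)$ be nonincreasing. Let $\mathcal W$ be the set of $x\in U$ such that $|a\cdot\tilde f(x)|<\psi(\|a\|)$ for infinitely many $a\in\mathbb Z^{n+1}$. Then*
$$\sum_{q\ge1}q^ng(\psi(q))<\infty\quad\Longrightarrow\quad\mathcal H^h(\mathcal W)=0.$$

Some hypotheses on $\Psi$ and $h$ are necessary. Examples in [HSS2] show that, already on the parabola, (a) fails for arbitrary non-monotone $\Psi$, and also fails for sufficiently irregular dimension functions.

**Corollary 2.** *Let $f$ be a nondegenerate immersion, let $\psi$ be positive and nonincreasing, and let $d-1<s<d$. In the real case take $\Psi(\mathbf q)=\psi(\|\mathbf q\|)$ and any smooth $\theta$. Then $\mathcal H^s(\mathcal W)$ is $0$ or $\infty$ according as*
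$$\sum_q q^n(\psi(q)/q)^{s+1-d}\quad(k=\mathbb R),\qquad\sum_q q^n\psi(q)^{s+1-d}\quad(k=\mathbb Q_p)$$
*converges or diverges. Formula (1) holds over both fields for every $v\ge n$.*

The inheritance theorems of Kleinbock [K1, K2] and Datta–Ghosh [DG1] say that, if $f$ is nondegenerate in $\mathcal L$ and $y_0\in\mathcal L$, then $w(f(x))\le w(y_0)$ almost everywhere. We strengthen this to a dimension bound.

**Theorem 3.** *Let $f:U\to k^n$ be nondegenerate in $\mathcal L$, let $y_0\in\mathcal L$, and let $v>w(y_0)$. Then*
$$\dim\{x\in U:w(f(x))\ge v\}\le d-1+\frac{w(y_0)+1}{v+1}.$$

**Corollary 4.** *For a connected real analytic submanifold $M\subset\mathbb R^n$ of dimension $d\ge1$, the following are equivalent.*

1. *The affine span of $M$ contains a point with $w=n$.*
2. *$M$ is extremal.*
3. *$\dim\{y\in M:w(y)\ge v\}=d-1+(n+1)/(v+1)$ for all $v\ge n$.*

The equivalence of the first two conditions is Kleinbock's. The third shows that the Dickinson–Dodson bound is sharp on every extremal analytic manifold.

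### Method

In [DG1], which builds on [KM, KT, K2], integer vectors are viewed in the lattice $\mathbb Z[1/p]^N\subset(\mathbb R\times\mathbb Q_p)^N$, and submodules of every rank are measured by the product of the real and $p$-adic sizes of their exterior products.

We use this product in the $p$-adic case, and the real size alone in the real case, to attach a height $\Phi\ge1$ to the set of approximating vectors that occur in a given cube. Divide the cube into $R^d$ subcubes. If the approximating functions behave like functions vanishing to order $m$, and about $R^{d-1}B$ subcubes contain solutions, then $\Phi$ falls by a factor of about $B^m$ in most of those subcubes. This can fail when the rank or the order drops, but that happens only boundedly often. So the total amount of branching is limited, and some scale gives an efficient cover.

The classification of functions by the sizes of their derivatives, and the split into large and small gradients in §6, are classical; compare [Be, Ber, BKM]. The proofs of Theorems 1 and 3 are self-contained.

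### Notation

Put $b=2$ if $k=\mathbb R$ and $b=p$ if $k=\mathbb Q_p$. A *cube* is a half-open dyadic cube or a $p$-adic ball. A cube of side $r\in b^{\mathbb Z}$ has diameter $r$ and Haar measure $r^d$.

We write $\mathcal H^h_\infty$ for Hausdorff content. We use the Hausdorff–Cantelli lemma: if $\sum_j\mathcal H^h_\infty(E_j)<\infty$, then $\mathcal H^h(\limsup E_j)=0$.

## 2. The height of a finite set of integer vectors

Let $S=\{\infty\}$ if $k=\mathbb R$ and $S=\{\infty,p\}$ if $k=\mathbb Q_p$. Let $\mathcal A\subset\mathbb Z^N\setminus\{0\}$ be finite and nonempty, let $W$ be its rational span, and let $e=\dim W$. Write $\det_W$ for the determinant with respect to a basis of $W\cap\mathbb Z^N$. Define
$$\Delta_\nu(\mathcal A)=\max_{a_1,\dots,a_e\in\mathcal A}|{\det}_W(a_1,\dots,a_e)|_\nu,\qquad \Phi(\mathcal A)=\prod_{\nu\in S}\Delta_\nu(\mathcal A).$$
Put $\Phi(\emptyset)=0$.

In the $p$-adic case, $\Phi(\mathcal A)$ is comparable to the volume of $\operatorname{conv}(\pm\mathcal A)\times\operatorname{span}_{\mathbb Z_p}\mathcal A$ divided by the covolume of $W\cap\mathbb Z[1/p]^N$.

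**Lemma 5.** *Let $\emptyset\ne\mathcal A'\subset\mathcal A$.*

*(i) $1\le\Phi(\mathcal A')\le\Phi(\mathcal A)$.*

*(ii) If $\mathcal A'$ and $\mathcal A$ have the same span and $L:k^N\to k$ is linear, then*
$$\Phi(\mathcal A')\max_{\mathcal A}|L|\le N\,\Phi(\mathcal A)\max_{\mathcal A'}|L|.$$

*(iii) There are $a_1,\dots,a_e\in\mathcal A$ such that every element of $\mathcal A$ equals $\sum c_ia_i$ with $c_i\in k$ and $|c_i|\le1$.*

*(iv) Suppose that all $a\in\mathcal A$ satisfy finitely many inequalities $|L_j(a)|_{\nu_j}\le c_j$, where $\nu_j\in S$, $c_j>0$, and $L_j$ is a linear form over $\mathbb Q_{\nu_j}$. Then*
$$\Phi(\mathcal A)\le\#\{a\in\mathbb Z^N:|L_j(a)|_{\nu_j}\le Nc_j\text{ for all }j\}.$$

*Proof.* (i) Every nonzero integer $z$ satisfies $\prod_{\nu\in S}|z|_\nu\ge1$. This gives the first inequality.

Let $W'$ be the span of $\mathcal A'$. Choose a tuple $\mathbf c$ in $\mathcal A$ that projects to a basis of $W/W'$. A basis of $W'\cap\mathbb Z^N$ extends to one of $W\cap\mathbb Z^N$. Hence $\det_W(\mathbf a',\mathbf c)=z\det_{W'}(\mathbf a')$ for all tuples $\mathbf a'$ in $\mathcal A'$, where $z$ is a fixed nonzero integer. Thus $\Delta_\nu(\mathcal A)\ge|z|_\nu\Delta_\nu(\mathcal A')$. Multiply over $S$.

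(ii) Choose $a_1,\dots,a_e\in\mathcal A'$ maximising $|\det_W|$ at the place of $k$. For $a\in\mathcal A$, Cramer's rule gives
$${\det}_W(a_1,\dots,a_e)\,a=\sum_i{\det}_W(a_1,\dots,a_{i-1},a,a_{i+1},\dots,a_e)\,a_i.$$
Applying $L$ proves the inequality with $\Phi$ replaced by the factor $\Delta_\nu$ belonging to $k$. At the other place, if there is one, $\Delta_\nu(\mathcal A')\le\Delta_\nu(\mathcal A)$.

(iii) Use the same identity with $\mathcal A'=\mathcal A$.

(iv) Let $\Lambda$ be the subgroup of $W\cap\mathbb Z^N$ defined by the $p$-adic inequalities. Its index $z$ is a power of $p$, and $z=1$ in the real case. All the determinants are divisible by $z$, so $\Phi(\mathcal A)\le\Delta_\infty(\mathcal A)/z$.

If $a_1,\dots,a_e$ realise $\Delta_\infty(\mathcal A)$, this quotient is the index of $\sum\mathbb Za_i$ in $\Lambda$. It therefore equals the number of points of $\Lambda$ in $\sum[0,1)a_i$. All these points satisfy the relaxed inequalities. ∎

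## 3. Local estimates

For a smooth function $F$ put
$$D_iF(x)=\max_{|\alpha|=i}|\partial^\alpha F(x)|,\qquad [F]_{x,r}=\max_{0\le i\le l}r^iD_iF(x).$$
The *order of $F$ at $(x,r)$* is the least $i$ attaining the last maximum. Let $T_xF$ be the Taylor polynomial of degree $l$ at $x$.

A *modulus* is a nondecreasing function $\omega:(0,1]\to[0,\infty)$ that tends to $0$ at $0$. Call $F$ *$\omega$-regular* on a cube $Q$ if
$$[F-T_xF]_{y,r}\le\omega(r)r^l\qquad(x,y\in Q,\ |x-y|\le r\le1).\tag{2}$$
Every smooth function is locally $\omega$-regular for some $\omega$. Over $\mathbb R$ this is Taylor's theorem. Over $\mathbb Q_p$ the power series expansion gives $\omega(r)=Cr$. Expanding $T_xF$ and using (2), we get, for the same $x,y,r$,
$$[T_xF]_{y,r}\ll[F]_{x,r},\qquad [F]_{y,r}\ll[F]_{x,r}+\omega(1)r^l.\tag{3}$$

**Lemma 6.** *Let $P\in k[x_1,\dots,x_d]$ have degree at most $l$. Let $1\le m\le l$ and $t>0$, and let $I$ be a cube of side $r$. Then*
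$$\{y\in I:|P(y)|<t^mD_mP(y)\}$$
*has measure $O(r^{d-1}t)$. The constant depends only on $k,d,l$.*

*Proof.* The directional derivatives $\partial_\xi^m$ with $\xi\in\{1\}\times\mathbb Z^{d-1}$ span the homogeneous constant-coefficient operators of order $m$. Indeed, a functional annihilating all of them gives a polynomial vanishing on $\mathbb Z^{d-1}$. Hence $D_mP\le C\max_\xi|\partial_\xi^mP|$, with $\xi$ ranging over a fixed finite set.

By Fubini's theorem it suffices to show that, for a one-variable polynomial $G\ne0$ of degree at most $l$, the set $\{|G|<Ct^m|G^{(m)}|\}$ has measure $O(t)$. Let $z_i$ be the roots of $G$ in $\bar k$, with multiplicity. Away from the roots, $G^{(m)}(x)/G(x)$ is $m!$ times the $m$-th elementary symmetric function of the numbers $(x-z_i)^{-1}$. So every point of the set lies within $O(t)$ of a root. The set is therefore covered by at most $l$ sets of diameter $O(t)$. ∎

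## 4. The covering theorem

**Theorem 7.** *Let $Q\subset k^d$ be a cube of side $1$, let $\phi:Q\to k^N$ be smooth, and let $\mathcal A\subset\mathbb Z^N\setminus\{0\}$ be finite. Suppose that $F_a=a\cdot\phi$ is $\omega$-regular on $Q$ for every $a\in\mathcal A$. Let $1\le m\le l$ and $0<\varepsilon<1$. Call $(x,a)\in Q\times\mathcal A$ a solution if*
$$|F_a(x)|\le\varepsilon,\qquad 1\le[F_a]_{x,1}<b,\qquad F_a\text{ has order }m\text{ at }(x,1).$$
*Let $E$ be the set of $x$ that occur in a solution. Then, for all $0<\gamma\le1$ and $\eta>0$,*
$$\mathcal H_\infty^{d-1+\gamma}(E)\ll\varepsilon^{-\eta}\big(\Phi(\mathcal A)\,\varepsilon^\gamma\big)^{1/m}.$$
*The implied constant depends only on $k,d,l,N,\omega,\eta$.*

*Proof.* Let $R$ be a large power of $b$, to be fixed at the end. Constants $C$ and implied constants do not depend on $R$, while $C_R$ may. Put $r_j=R^{-j}$, and let $K$ be the least integer with $r_K\le\varepsilon$.

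**Step 1: profiles.** Let $(x,a)$ be a solution. For $0\le j\le K$, let $m_j$ be the order of $F_a$ at $(x,r_j)$, and define $\rho_j\in b^{\mathbb Z}$ by
$$\rho_j\le[F_a]_{x,r_j}<b\rho_j.$$
Call the sequence $(m_j,\rho_j)_j$ the *profile* of the solution. The definitions give
$$R^{-m_j}\le\frac{[F_a]_{x,r_{j+1}}}{[F_a]_{x,r_j}}\le R^{-m_{j+1}}.$$
Consequently
$$m=m_0\ge m_1\ge\dots\ge m_K\ge0,\qquad\rho_j\ge r_j^l.$$
Also $[F_a]_{x,r_K}\le\max(\varepsilon,br_K)\le b\varepsilon$, and therefore
$$\prod_{j<K}R^{-m_j}\le b\varepsilon.\tag{4}$$

We have $\rho_0=1$, and each $\rho_{j+1}/\rho_j$ is a power of $b$ in $[R^{-l},1]$. So there are at most $(C\log R)^K$ profiles. Fix one, and consider only solutions with that profile.

For a cube $I\subset Q$ of side $r_j$, let $\mathcal A_I$ be the set of $a$ that occur in a solution $(x,a)$ with $x\in I$. By (3),
$$|F_a(y)|\ll\rho_j\qquad(a\in\mathcal A_I,\ y\in I).\tag{5}$$

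**Step 2: labels.** An *edge* at level $j<K$ is a pair of cubes $I\supset J$, of sides $r_j$ and $r_{j+1}$, with $\mathcal A_J\ne\emptyset$. Note that $\mathcal A_J\subset\mathcal A_I$. Call the edge *good* if
$$\omega(r_j)\le R^{-l},\qquad m_j=m_{j+1}\ge1,\qquad \operatorname{span}\mathcal A_J=\operatorname{span}\mathcal A_I.$$
For a good edge write $\mu=m_j$. Then $\rho_{j+1}=R^{-\mu}\rho_j$.

The *label* of a good edge is the least power $B$ of $b$, with $1\le B<R$, such that
$$|F_a(y)|\le B^\mu\rho_{j+1}\qquad\text{for all }a\in\mathcal A_I,\ y\in J.\tag{6}$$
Here $a$ ranges over the set attached to the larger cube $I$. If there is no such $B$, or if the edge is not good, the label is $R$.

*Claim A. A good edge with label $B$ satisfies $\Phi(\mathcal A_J)\le CB^{-\mu}\Phi(\mathcal A_I)$.*

For $B=1$ this follows from Lemma 5(i). Otherwise (6) fails for $B/b$, so some $y\in J$ satisfies
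$$\max_{a\in\mathcal A_I}|F_a(y)|>(B/b)^\mu\rho_{j+1}.$$
On the other hand, $\max_{a\in\mathcal A_J}|F_a(y)|\ll\rho_{j+1}$ by (5). Apply Lemma 5(ii) with $L(a)=F_a(y)$.

*Claim B. For given $I$ and $B$, at most $CR^{d-1}B$ edges $I\supset J$ have label $B$.*

This is trivial for $B=R$. Suppose that $B<R$, so that the edges in question are good and satisfy (6).

Choose $a_1,\dots,a_e\in\mathcal A_I$ as in Lemma 5(iii). Choose solutions $(x_i,a_i)$ with $x_i\in I$, and put $P_i=T_{x_i}F_{a_i}$. By (2), (3) and $\rho_j\ge r_j^l$,
$$[P_i]_{y,r_j}\ll\rho_j,\qquad[F_{a_i}-P_i]_{y,r_j}\le R^{-l}\rho_j\qquad(y\in I).\tag{7}$$

Let $I\supset J$ have label $B$, and take a solution $(x,a)$ with $x\in J$. Then $r_j^\mu D_\mu F_a(x)\ge\rho_j$. By the choice of the $a_i$, some $i$ satisfies $r_j^\mu D_\mu F_{a_i}(x)\ge\rho_j/N$.

The first bound in (7) shows that $r_j^\mu D_\mu P_i$ varies by $O(\rho_j/R)$ on $J$. Together with the second bound, this gives, for $R$ large,
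$$r_j^\mu D_\mu P_i(y)\ge\frac{\rho_j}{2N}\qquad(y\in J).$$
By (6) and (7), we also have
$$|P_i(y)|\le(B/R)^\mu\rho_j+R^{-l}\rho_j\le2(B/R)^\mu\rho_j\qquad(y\in J).$$
Hence $J$ lies in the set of Lemma 6 for the polynomial $P_i$, the order $\mu$, and $t=5NBr_{j+1}$.

There are at most $N$ such sets, and their total measure is $O(r_j^{d-1}Br_{j+1})$. Dividing by the measure $r_{j+1}^d$ of $J$ proves the claim.

**Step 3: the bound on the labels.** Every point occurring in a solution determines a chain $Q=I_0\supset\dots\supset I_K$, with labels $B_0,\dots,B_{K-1}$. There are at most $(C\log R)^K$ label sequences. Fix one that occurs, and let $E'$ be the corresponding set of points.

Along a chain, the order drops at most $l$ times and the span drops at most $N$ times. The inequality $\omega(r_j)>R^{-l}$ holds for at most $j_0=j_0(R,\omega,l)$ indices. So at most $j_0+l+N$ edges have $m_j\ge1$ and are not good. Each of these has $B_j^{m_j}\le R^l$.

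Apply Claim A to the good edges and Lemma 5(i) to the others. Since $\Phi(\mathcal A_{I_K})\ge1$, we obtain
$$\prod_{j<K}B_j^{m_j}\le C_RC^K\Phi(\mathcal A).\tag{8}$$

**Step 4: choosing the scale.** By Claim B, for each $0\le t\le K$, the set $E'$ is covered by at most $\prod_{j<t}(CR^{d-1}B_j)$ cubes of side $R^{-t}$. Thus
$$\mathcal H_\infty^{d-1+\gamma}(E')\le C^KX,\qquad X=\min_{0\le t\le K}\ \prod_{j<t}(B_jR^{-\gamma}).$$

Since $(m_j)$ is nonincreasing, each set $\{j<K:m_j\ge i\}$ is an initial segment. Therefore, by (4) and (8),
$$X^m\le\prod_{i=1}^m\ \prod_{\substack{j<K\\ m_j\ge i}}(B_jR^{-\gamma})=\prod_{j<K}(B_jR^{-\gamma})^{m_j}\le C_RC^K\Phi(\mathcal A)(b\varepsilon)^\gamma.$$

Summing over profiles and label sequences gives
$$\mathcal H_\infty^{d-1+\gamma}(E)\le C_R(C\log R)^{2K}\big(\Phi(\mathcal A)\varepsilon^\gamma\big)^{1/m}.$$
Fix $R$ large enough for Claim B and so that $(C\log R)^2\le R^\eta$. Since $R^K\le R/\varepsilon$, the theorem follows. ∎

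## 5. Proof of Theorem 3

Fix $u,v',\gamma$ with
$$w(y_0)<u<v'<v,\qquad \frac{u+1}{v'+1}<\gamma\le1.$$
It suffices to show that $\{x:w(f(x))\ge v\}$ is $\mathcal H^{d-1+\gamma}$-null in each sufficiently small cube $Q$ with closure in $U$. After an affine change of parameter, $Q$ has side $1$.

Let $H$ be a large power of $b$. Put $\kappa=1/H$ if $k=\mathbb R$ and $\kappa=1$ if $k=\mathbb Q_p$. Set
$$F_a=\kappa\,a\cdot\tilde f,\qquad L(a)=\kappa\,a\cdot\tilde y_0.$$
Since $w(y_0)$ is finite, $L$ vanishes at no nonzero integer vector. Since $w(y_0)<u$,
$$|L(a)|\gg H^{-u-1}\qquad(0<\|a\|\le2(n+1)bH).\tag{9}$$

By nondegeneracy, $G\mapsto[G\circ f]_{x,1}$ is a norm on the space of affine functions $G$ on $\mathcal L$. By compactness these norms are uniformly equivalent for $x\in Q$. So there is a fixed modulus $\omega$ such that
$$[F_a]_{x,1}<b\rho\text{ for some }x\in Q\quad\Longrightarrow\quad F_a\text{ is }\rho\omega\text{-regular on }Q\text{ and }|L(a)|\ll\rho.\tag{10}$$

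Let $E_H$ be the set of $x\in Q$ such that $|F_a(x)|\le H^{-v'-1}$ for some $a$ with $H\le\|a\|<bH$. If $w(f(x))\ge v$, then $x$ lies in infinitely many $E_H$.

Classify these pairs $(x,a)$ by the order $m$ at $(x,1)$ and by the number $\rho\in b^{\mathbb Z}$ with $\rho\le[F_a]_{x,1}<b\rho$. By (9) and (10), $H^{-u-1}\ll\rho\ll1$. So there are $O(\log H)$ classes. For large $H$, each class has $\varepsilon:=H^{-v'-1}/\rho<1$, and hence $m\ge1$.

Let $\mathcal A$ be the set of vectors occurring in one class. By Lemma 5(iv),
$$\Phi(\mathcal A)\le\#\{a\in\mathbb Z^{n+1}:\|a\|\le(n+1)bH,\ |L(a)|\le C\rho\}\ll\rho H^{u+1}.$$
The last bound holds because, by (9), the values $L(a)$ being counted are $\gg H^{-u-1}$ apart.

Multiply the $F_a$ by a scalar of absolute value $1/\rho$ and apply Theorem 7. The class contributes $(d-1+\gamma)$-dimensional content
$$\ll H^{(v'+1)\eta}\big(\rho^{1-\gamma}H^{u+1-\gamma(v'+1)}\big)^{1/m}.$$
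For small $\eta$, this is $O(H^{-c})$ with a fixed $c>0$. Hence $\sum_H\mathcal H_\infty^{d-1+\gamma}(E_H)<\infty$, and the Hausdorff–Cantelli lemma completes the proof. ∎

## 6. Proof of Theorem 1

To treat Hausdorff measure we must absorb the loss $\varepsilon^{-\eta}$ in Theorem 7. Solutions with large gradient can be counted directly, without loss. Solutions with small gradient satisfy an extra condition, which lowers $\Phi$ by a power of the height.

### 6.1 One block of vectors

**Proposition 8.** *Fix an admissible $h$, a cube $Q$ of side at most $1$, a modulus $\omega$, and numbers $N$ and $A\ge1$. Let $H$ be large. Suppose that a smooth map $\phi:Q\to k^N$, a finite set $\mathcal A\subset\mathbb Z^N\setminus\{0\}$, and numbers $V,\varepsilon>0$ satisfy the following conditions, with fixed implied constants.*

*(H1) For $a\in\mathcal A$, the function $F_a=a\cdot\phi$ is $\omega$-regular, and $[F_a]_{x,1}\asymp1$ for $x\in Q$.*

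*(H2) For $z\in Q$ and $\delta_0,\delta_1\ge1/H$, both the cardinality and the height $\Phi$ of*
$$\mathcal A(z,\delta_0,\delta_1)=\{a\in\mathcal A:|F_a(z)|\le\delta_0,\ D_1F_a(z)\le\delta_1\}$$
*are $O(V\delta_0\delta_1)$.*

*(H3) $H^{-A}\le\varepsilon\le H^{-1}$ and $Vg(\varepsilon)\le1$.*

*Then*
$$\mathcal H^h_\infty\{x\in Q:|F_a(x)|\le\varepsilon\text{ for some }a\in\mathcal A\}\ll Vg(\varepsilon)+H^{-1/(4l^2)}.$$

*Proof.* Let $r$ be the least power of $b$ with $r\ge H^{-1/(2l)}$. Then $\varepsilon\le1/H\le r^{2l}$. We split the pairs $(x,a)$ with $|F_a(x)|\le\varepsilon$ into two kinds.

**Large gradient: $D_1F_a(x)\ge r$.** Fix $t\in b^{\mathbb Z}$ with $r\le t\ll1$, and consider the pairs with $t\le D_1F_a(x)<bt$. By (H1) and $l\ge2$, for $y,y'\in Q$,
$$\begin{aligned}|\nabla F_a(y')-\nabla F_a(y)|&\ll|y'-y|,\\ |F_a(y')-F_a(y)-\nabla F_a(y)\cdot(y'-y)|&\ll|y'-y|^2.\end{aligned}\tag{11}$$

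Divide $Q$ into $O(t^{-d})$ cubes $I$ of side $ct$, where $c$ is a small fixed power of $b$. Fix $z\in I$. By (11), every $a$ that occurs with some $x\in I$ lies in $\mathcal A(z,Ct^2,Ct)$. So $O(Vt^3)$ vectors occur in $I$.

For each of them, (11) gives a coordinate direction along which
$$|F_a(y)-F_a(y')|\ge\tfrac12t|y-y'|\qquad(y,y'\in I).$$
Thus $\{y\in I:|F_a(y)|\le C\varepsilon\}$ has measure $O(t^{d-2}\varepsilon)$.

Divide $I$ into cubes whose side is the power of $b$ in $(\varepsilon/b,\varepsilon]$. Those meeting $\{|F_a|\le\varepsilon\}$ lie in the preceding set. There are therefore $O(t^{d-2}\varepsilon^{1-d})$ of them, and their total $h$-content is $O(t^{d-2}g(\varepsilon))$.

The contribution of this $t$ is
$$\ll t^{-d}\cdot Vt^3\cdot t^{d-2}g(\varepsilon)=tVg(\varepsilon).$$
Summing over $t$ gives $O(Vg(\varepsilon))$.

**Small gradient: $D_1F_a(x)<r$.** Classify the pairs by the order $m$ at $(x,r)$ and by the number $\rho\in b^{\mathbb Z}$ with $\rho\le[F_a]_{x,r}<b\rho$. From (H1), $|F_a(x)|\le r^{2l}$ and $D_1F_a(x)<r$, we get
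$$r^l\ll\rho\ll r^2,\qquad\rho\ll r^m.\tag{12}$$
There are $O(\log H)$ classes. For large $H$, each has $\varepsilon/\rho<1$, and hence $m\ge1$.

Fix a class, a cube $I\subset Q$ of side $r$, and $z\in I$. Let $\mathcal A'$ be the set of vectors that occur in this class with $x\in I$. By (3) and (12), $[F_a]_{z,r}\ll\rho\ll r^2$ for $a\in\mathcal A'$. Hence $\mathcal A'\subset\mathcal A(z,C\rho,Cr)$, and
$$\Phi(\mathcal A')\ll V\rho r.$$

Rescale $I$ to side $1$, and multiply the functions by a scalar of absolute value $1/\rho$. The resulting functions are $(r^l/\rho)\omega$-regular, hence $C\omega$-regular. The pairs in our class become solutions in the sense of Theorem 7, with $\varepsilon/\rho$ in place of $\varepsilon$.

Fix $0<\eta<\min(\sigma,1/(12Al^2))$ and put $\gamma=\sigma-\eta$. Scaling back, the class contributes $(d-1+\gamma)$-dimensional content in $I$ at most a constant times
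$$r^{d-1+\gamma}\varepsilon^{-\eta}\big(Vr\rho^{1-\gamma}\varepsilon^\gamma\big)^{1/m}\ll r^d\varepsilon^{-\eta}(Vr\varepsilon^\gamma)^{1/m}.$$
Here we used $\rho\ll r^m$.

Admissibility gives $t^{\sigma+\eta}\ll g(t)\ll t^\gamma$ for $0<t\le1$. The upper bound shows that $\mathcal H^h_\infty\ll\mathcal H^{d-1+\gamma}_\infty$ on subsets of $Q$. The lower bound and (H3) show that $V\varepsilon^\gamma\ll\varepsilon^{-2\eta}$.

Summing over the $O(r^{-d})$ cubes and over the classes, we obtain $h$-content
$$\ll\varepsilon^{-3\eta}r^{1/l}\log H\ll H^{3A\eta-1/(2l^2)}\log H\ll H^{-1/(4l^2)}.\qquad∎$$

### 6.2 Localisation

Let $Z$ be the set of points at which some $\nabla f_i$ vanishes. By nondegeneracy, each $f_i$ has at every point a nonzero derivative of some order between $1$ and $l$. So $Z$ lies in the union of the hypersurfaces
$$\{\partial^\alpha f_i=0,\ \nabla\partial^\alpha f_i\ne0\},\qquad1\le|\alpha|<l.$$
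These have dimension at most $d-1$, so they are $\mathcal H^h$-null. The same argument shows that the zero set of $a\cdot\tilde f$ is $\mathcal H^h$-null for each nonzero $a\in\mathbb Z^{n+1}$.

It therefore suffices to work on a small cube $Q$ with closure in $U\setminus Z$. On $Q$ we have
$$D_1f_i\gg1\qquad(1\le i\le n).\tag{13}$$

In each of the two cases we shall construct blocks with parameters $H\in b^{\mathbb Z}$, $V$ and $\varepsilon_0$, where $H\ge1$. There will be $O((1+\log H)^n)$ blocks for each $H$, and they will satisfy
$$H^2\le V\le H^{n+1},\qquad\sum_{\text{blocks}}Vg(\varepsilon_0)<\infty.\tag{14}$$

Put $A=(n+3)/\sigma$ and $\varepsilon=\max(\varepsilon_0,H^{-A})$. Since $Vg(H^{-A})\le1/H$ for large $H$, the sum $\sum Vg(\varepsilon)$ still converges. In particular $Vg(\varepsilon)\le1$ for large $H$, so $g(\varepsilon)\le H^{-2}$. As $g(t)\ge g(1)\min(t,1)$, it follows that $\varepsilon\le1/H$ for large $H$. Thus (H3) holds.

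The bounds in Proposition 8 are then summable over the blocks. It remains to construct the blocks, verify (H1) and (H2), and check that the corresponding limsup set contains $\mathcal W\cap Q$ up to a null set.

### 6.3 The real case

Index the blocks by the nonzero vectors $\mathbf H=(H_1,\dots,H_n)$ with $H_i\in\{0,1,2,4,\dots\}$. The block consists of those $\mathbf q$ with $H_i\le|q_i|<2H_i$ when $H_i>0$, and $q_i=0$ when $H_i=0$. Put
$$H=\max_iH_i,\qquad V=H\prod_i\max(1,H_i),\qquad\varepsilon_0=\Psi(\mathbf H)/H.$$

To verify (14), consider the set of $\mathbf q$ with $H_i/2<q_i\le H_i$ when $H_i>0$, and $q_i=0$ otherwise. These sets are disjoint for different $\mathbf H$, and each has $\gg V/H$ elements. By monotonicity, each element satisfies
$$\|\mathbf q\|\,g(\Psi(\mathbf q)/\|\mathbf q\|)\ge\tfrac12Hg(\varepsilon_0).$$
So (14) follows from the convergence hypothesis.

Take $N=n+2$ and $\phi=H^{-1}(1,f,\theta)$. Let $\mathcal A$ consist of the vectors $(a_0,\mathbf q,1)$ with $\mathbf q$ in the block and $|a_0|\le CH$. On the block we have $\Psi(\mathbf q)\le H\varepsilon\le 1$ for large $H$. Thus, if $C$ is large enough, every $x\in\mathcal W\cap Q$ lies in the set of Proposition 8 for infinitely many blocks.

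The coefficients of $F_a$ with respect to $1,f,\theta$ are bounded. Nondegeneracy and compactness give $\max_{1\le i\le l}D_i(\mathbf q\cdot f)\gg H$ on $Q$, while the derivatives of $\theta$ are bounded. This proves (H1) for large $H$.

For (H2), Lemma 5(iv) reduces both bounds to counting the $a=(a_0,\dots,a_{n+1})\in\mathbb Z^{n+2}$ with
$$|a_j|\le2N\max(1,H_j)\ \ (1\le j\le n),\qquad|a_{n+1}|\le N,$$
$$|F_a(z)|\le N\delta_0,\qquad D_1F_a(z)\le N\delta_1.$$
Choose $i$ with $H_i=H$. There are $O(V/H^2)$ choices for the coordinates other than $a_0$ and $a_i$. By (13), the gradient condition then leaves $O(1+H\delta_1)$ choices for $a_i$. The remaining condition leaves $O(1+H\delta_0)$ choices for $a_0$. The total is $O(V\delta_0\delta_1)$.

Proposition 8 and the Hausdorff–Cantelli lemma now prove Theorem 1(a).

### 6.4 The p-adic case

There is one block for each power $H\ge1$ of $p$. Take $N=n+1$, $\phi=\tilde f$, and
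$$\mathcal A=\{a\in\mathbb Z^{n+1}\setminus p\mathbb Z^{n+1}:H\le\|a\|<pH\},$$
$$V=H^{n+1},\qquad\varepsilon_0=\max_{j\ge0}p^j\psi(p^jH).$$

By condensation, $\Sigma:=\sum_HH^{n+1}g(\psi(H))$ is finite. In particular $\psi(H)\ll H^{-2}$, so the maximum exists. Since $g(p^jt)\le p^jg(t)$,
$$\sum_HVg(\varepsilon_0)\le\sum_{j\ge0}\sum_Hp^jH^{n+1}g(\psi(p^jH))\le\Sigma\sum_{j\ge0}p^{-nj}<\infty.$$
This is (14).

Let $x\in\mathcal W\cap Q$, and write each approximating vector as $p^ja$ with $a\notin p\mathbb Z^{n+1}$. If $H\le\|a\|<pH$, then
$$|F_a(x)|<p^j\psi(p^jH)\le\varepsilon.$$
If one $a$ occurs for infinitely many $j$, then $F_a(x)=0$, and such $x$ form a null set by §6.2. Otherwise $x$ lies in the set of Proposition 8 for infinitely many $H$.

Every $a\in\mathcal A$ has $p$-adic norm $1$. So (H1) follows from nondegeneracy and compactness.

For (H2), by Lemma 5(iv) it suffices to count the $a\in\mathbb Z^{n+1}$ with
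$$\|a\|\le NpH,\qquad|F_a(z)|\le N\delta_0,\qquad D_1F_a(z)\le N\delta_1.$$
A $p$-adic ball of radius $\delta$ contains $O(1+H\delta)$ integers of size $O(H)$. There are $O(H^{n-1})$ choices for $a_2,\dots,a_n$. By (13) there are then $O(1+H\delta_1)$ choices for $a_1$, and finally $O(1+H\delta_0)$ choices for $a_0$. The total is $O(V\delta_0\delta_1)$.

Proposition 8 and the Hausdorff–Cantelli lemma prove Theorem 1(b). ∎

## 7. Proofs of the corollaries

We use three published results. In the first two, $\psi$ is positive and nonincreasing, and $d-1<s<d$.

* **[BBV, Theorem 2].** On a real nondegenerate $d$-manifold, with $\theta\in C^2$, divergence of $\sum q^n(\psi(q)/q)^{s+1-d}$ implies $\mathcal H^s(\mathcal W)=\infty$.
* **[DG2]; see also the statement in [HSW].** Let $f(x)=(x,G(x))$ be a nondegenerate analytic map on a ball in $\mathbb Q_p^d$. Suppose that $f$ and $\nabla f$ are bounded by $1$, and that the second difference quotients are bounded by $1/2$. Then divergence of $\sum q^n\psi(q)^{s+1-d}$ implies $\mathcal H^s(\mathcal W)=\infty$.
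* **[DD].** On an extremal $C^1$ submanifold of $\mathbb R^n$ of dimension $d$, the set $\{w\ge v\}$ has dimension at least $d-1+(n+1)/(v+1)$ for $v\ge n$.

*Proof of Corollary 2.* The convergence case is Theorem 1 with $g(r)=r^{s+1-d}$. The divergence case follows from the first two results above.

In the $p$-adic case, the required normalisation is obtained locally by writing the manifold as a graph and multiplying its coordinates by powers of $p$, say at most $p^j$. A point of the new manifold that is approximable with respect to $q\mapsto\psi(p^jq)$ corresponds to a $\psi$-approximable point of the original one. By monotonicity, this change of $\psi$ preserves divergence.

For $v>n$, formula (1) follows by taking $\psi$ to be a power function. For $v=n$ it is trivial. ∎

*Proof of Corollary 4.* A connected analytic manifold is nondegenerate in its affine span near each of its points, for some $l$. Suppose that condition 1 holds. Theorem 3 gives the upper bound in condition 3 for every $v>n$. This bound is less than $d$, so $M$ is extremal, and [DD] supplies the lower bound. Thus 1 implies 3. Clearly 3 implies 2, and 2 implies 1. ∎
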